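\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\one}{\mathbf 1}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Stability and instability of modons]{Nonlinear stability and instability of Larichev--Reznik modons on the $\beta$-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Larichev--Reznik modons are explicit travelling dipoles of the Charney--Hasegawa--Mima equation. Their stability has been disputed since the 1980s. We settle the problem for the fundamental westward modons of every radius and speed. Each of them is orbitally stable in the enstrophy norm, for all time and with a linear bound, under perturbations that are odd about its axis. Without this symmetry each of them has exactly one growing mode and is nonlinearly unstable, even modulo rigid motions. We also show that slow eastward modons are nonlinearly unstable within the odd class. The stability proof uses a supporting functional with a free Casimir multiplier.
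\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The Charney--Hasegawa--Mima equation}
Fix $\beta>0$ and $\kappa>0$. In the plane $\R^2$ we consider
\begin{equation}\label{chm}
\partial_tq+\nabla^\perp\cG\zeta\cdot\nabla q=0,\qquad q=\zeta+\beta x_2,
\end{equation}
where $\cG=(\kappa^2-\Delta)^{-1}$ and $\nabla^\perp=(\partial_2,-\partial_1)$. This is the quasi-geostrophic equation on the $\beta$-plane: $q$ is the potential vorticity, $1/\kappa$ is the deformation radius, and the $x_1$-axis points east. The same equation describes drift waves in a magnetized plasma \cite{HM}.

We write $\ip{\cdot}{\cdot}$ for the real $L^2$ product, and use the norms
\[
\|u\|_{H^1}^2=\int|\nabla u|^2+\kappa^2u^2\,dx,\qquad \|\zeta\|_{H^{-1}}=\|\cG\zeta\|_{H^1}.
\]
The words \emph{odd} and \emph{even} refer to the variable $x_2$ unless we say otherwise.

The kernel of $\nabla\cG$ is integrable and has the Biot--Savart singularity. In particular the term $\beta\partial_1\cG\zeta$ in \eqref{chm} is bounded on every $L^s$, and the theory of Yudovich \cite{Y} applies. For $\zeta_0\in L^2\cap L^\infty$ there is a unique global weak solution $\zeta\in C([0,\infty);L^2)\cap L^\infty_{\rm loc}([0,\infty);L^\infty)$. It has the following standard properties.
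\begin{itemize}
\item[(i)] The velocity generates an area-preserving flow, along which $q$ is constant.
\item[(ii)] The energy norm $\|\zeta\|_{H^{-1}}$ and the enstrophy norm $\|\zeta\|_{L^2}$ are conserved.
\item[(iii)] Odd data give odd solutions, and then the flow preserves $\Pi=\{x_2>0\}$.
\end{itemize}
Odd solutions are the same as flows in $\Pi$ along a rigid zonal wall.

\subsection{Modons}
Larichev and Reznik \cite{LR} found travelling dipoles of \eqref{chm} with a circular core. By scaling we take the core to be the unit disk $D$. The speed $c\neq0$ must satisfy
\[
p^2:=\kappa^2+\beta/c>0,
\]
and we take $p>0$. Thus either $c<-\beta/\kappa^2$ (the \emph{westward} case) or $c>0$ (the \emph{eastward} case). Let $J_m,K_m$ be the usual Bessel functions, and let $j_{m,n}$ be the $n$-th positive zero of $J_m$. Let $k$ be the least positive root of
\begin{equation}\label{match}
\frac{J_2(k)}{kJ_1(k)}=-\frac{K_2(p)}{pK_1(p)}.
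\end{equation}
The left side is positive on $(0,j_{1,1})$ and runs from $-\infty$ to $0$ on $(j_{1,1},j_{2,1})$. Hence $j_{1,1}<k<j_{2,1}$. In polar coordinates set
\begin{equation}\label{U}
U(r)=\begin{cases}
1+\dfrac{p^2}{k^2}\Big(1-\dfrac{J_1(kr)}{rJ_1(k)}\Big),&r\le1,\\[3mm]
\dfrac{K_1(pr)}{rK_1(p)},&r\ge1.
\end{cases}
\end{equation}
By \eqref{match}, $U$ is $C^1$. The (fundamental) \emph{modon} is
\[
\bar\psi=cx_2U(r),\qquad \bar\zeta=(\kappa^2-\Delta)\bar\psi .
\]
Its stream function in the moving frame is $\Psi=\bar\psi-cx_2$. Put
\[
\mu=\kappa^2+k^2,\qquad \nu=\kappa^2-p^2=-\frac\beta c,\qquad \Lambda=\mu-\nu=k^2+p^2,\qquad w=\nu+\Lambda\one_D .
\]
A direct computation gives
\begin{equation}\label{rel}
\bar q:=\bar\zeta+\beta x_2=w\Psi,\qquad\text{that is,}\qquad \bar\zeta=\nu\bar\psi+\Lambda\one_D\Psi .
\end{equation}
So $\bar\zeta(x_1-ct,x_2)$ solves \eqref{chm}. Note that $\nu>0$ exactly in the westward case.

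In the moving frame, a perturbation $\phi=\zeta-\bar\zeta$ satisfies
\begin{equation}\label{pert}
\partial_t\phi+(\nabla^\perp\Psi+\nabla^\perp\cG\phi)\cdot\nabla\phi=\cB\phi,\qquad
\cB\phi:=-\nabla^\perp\cG\phi\cdot\nabla\bar q=wT\cG\phi,
\end{equation}
where $T=\nabla^\perp\Psi\cdot\nabla$. The linearized operator is $L=-T+\cB$, acting in $L^2$.

\subsection{The stability problem}
Modons are standard models of ocean eddies, atmospheric blocking and plasma vortices; see \cite{FLMR,Mc}. Proofs of their stability were proposed by Laedke and Spatschek \cite{LS} and by Sakuma and Ghil \cite{SG}, among others. Nycander \cite{Ny} and Muzylev and Reznik \cite{MR} showed that the proofs then available were incorrect. One difficulty is that $\bar q$ is not a single-valued function of $\Psi$ in the plane. Another is that the second variation of the energy-Casimir functional is indefinite.

Simulations and formal asymptotics indicate that a slightly tilted westward modon turns away from its path \cite{MKT,NI,Ny}. Eastward modons were long believed to be stable, but Davies, Sutyrin and Berloff \cite{DSB} observed numerically that they can lose their symmetry. To our knowledge, neither nonlinear stability nor nonlinear instability has been proved for any Larichev--Reznik modon with $\beta\ne0$.

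More is known when $\beta=0$. If also $\kappa=0$, the modon becomes the Lamb dipole. Abe and Choi \cite{AC} proved its orbital stability for odd vorticities that are nonnegative in $\Pi$, and Lai, Qin and Zhan \cite{LQZ} treated $\kappa>0$. Li, Song and Zhou \cite{LSZ} made the result of \cite{AC} quantitative and proved spectral stability without symmetry; see also Numero and Ventura \cite{NV}. Abe, Choi, Jeong and Qin \cite{ACJQ} recently removed the sign condition in the half-plane. In all these works the fluid outside the core carries no background vorticity, whereas $\bar q$ is unbounded.

\subsection{Main results}

\begin{theorem}\label{thm1}
Let $c<-\beta/\kappa^2$. There are $\delta_0,C>0$ such that, for every odd $\zeta_0\in L^2\cap L^\infty$ with $\|\zeta_0-\bar\zeta\|_{L^2}\le\delta_0$, the solution of \eqref{chm} satisfies
\[
\sup_{t\ge0}\ \inf_{a\in\R}\|\zeta(t)-\bar\zeta(\cdot-(a,0))\|_{L^2}\le C\|\zeta_0-\bar\zeta\|_{L^2}.
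\]
\end{theorem}

The symmetry assumption cannot be dropped for any value of the parameters. Let $\mathcal O$ be the set of all translates of $\bar\zeta$. Let $\mathcal O'\supset\mathcal O$ be the set of its images under orientation-preserving rigid motions.

\begin{theorem}\label{thm2}
Let $c<-\beta/\kappa^2$. The spectrum of $L$ in the open right half-plane consists of one algebraically simple eigenvalue $\sigma>0$. It has an even real eigenfunction $f\in L^2\cap L^\infty$. There is $\varepsilon_0>0$ such that, for all small $\delta>0$, the solution with initial value $\bar\zeta+\delta f$ satisfies
\[
\operatorname{dist}_{H^{-1}}(\zeta(t),\mathcal O')\ge\varepsilon_0\quad\text{for some }t\le\sigma^{-1}\log(1/\delta).
\]
\end{theorem}

For eastward modons even the conclusion of Theorem \ref{thm1} can fail.

\begin{theorem}\label{thm3}
There is $b_0=b_0(\kappa)>0$ such that the following holds for $0<c\le\beta/b_0$. The operator $L$ has a positive eigenvalue with an odd eigenfunction. There are an odd $f\in L^2\cap L^\infty$ and $\varepsilon_0,C>0$ such that, for all small $\delta>0$, the solution with initial value $\bar\zeta+\delta f$ satisfies
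\[
\operatorname{dist}_{H^{-1}}(\zeta(t),\mathcal O)\ge\varepsilon_0\quad\text{for some }t\le C\log(1/\delta).
\]
\end{theorem}

\begin{remark}
Theorem \ref{thm1} needs no condition on the sign, support, mass or impulse of the perturbation. Its constants do not depend on $\|\zeta_0\|_{L^\infty}$. Since $\kappa\|\cdot\|_{H^{-1}}\le\|\cdot\|_{L^2}$, the other two theorems give instability in both the energy norm and the enstrophy norm.
\end{remark}

\begin{remark}
We do not decide the stability of eastward modons with $c>\beta/b_0$. Nor do we treat the shielded modons given by the higher roots of \eqref{match}. The growing mode in Theorem \ref{thm3} keeps the symmetry of the dipole, so it is not the one seen in \cite{DSB}.
\end{remark}

Our starting point is Wang's work \cite{W} on semistable Euler flows in bounded domains, which refines the supporting functionals of Wolansky and Ghil \cite{WG0,WG}. We take two ideas from it. First, the energy-Casimir functional is bounded by its Legendre dual, with a free multiplier for one more Casimir. Optimizing the multiplier adds a positive term of rank one to the second variation. Second, a remaining null direction is removed because a ground state has constant sign.

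In \cite{W} the second variation is assumed to be nonnegative. Here it is the form
\[
\fa(u)=\|u\|_{H^1}^2-\int wu^2\,dx\qquad\text{of the operator}\qquad A=-\Delta+p^2-\Lambda\one_D,
\]
which has a negative direction even in the odd class. The next lemma says that the enstrophy of the core compensates for this direction. Put
\[
\xi=\partial_1\bar\psi,\qquad \eta=\frac{\one_D\Psi}{\|\Psi\|_{L^2(D)}},\qquad \fb(u)=\fa(u)+\mu\ip u\eta^2 .
\]

\begin{lemma}\label{key}
For every modon, westward or eastward, there is $c_0>0$ such that $\fb(u)\ge c_0\|u\|_{H^1}^2$ for all odd $u\in H^1$ with $\ip u\xi=0$.
\end{lemma}

In the even class of a westward modon, the same two ideas show that exactly one negative direction survives all Casimir constraints, and that no null direction does. This produces a growing mode. For that step we follow the method of Lin \cite{L1}, and for Theorem \ref{thm3} also his expansion at the translation mode \cite{L3}.

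Section 2 collects facts about $A$ and $T$. Section 3 proves Lemma \ref{key} and its even counterpart, and Section 4 proves Theorem \ref{thm1}. Growing modes are constructed in Section 5. Section 6 proves Theorems \ref{thm2} and \ref{thm3}.

\section{Preliminaries}

From \eqref{U} we have
\[
U'=\frac{p^2J_2(kr)}{krJ_1(k)}\quad(r\le1),\qquad U'=-\frac{pK_2(pr)}{rK_1(p)}\quad(r\ge1).
\]
Since $j_{1,1}<k<j_{2,1}$, it follows that
\begin{equation}\label{mono}
U'(r)<0\ \text{ for }r>0,\qquad U(1)=1,\qquad \gamma:=-U'(1)=2+\frac{pK_0(p)}{K_1(p)}.
\end{equation}
By \eqref{rel}, $\bar\zeta$ is Lipschitz and decays exponentially together with its gradient. Thus $\bar\psi\in H^3$, and $\nabla\Psi$ is bounded and Lipschitz. Differentiating \eqref{rel} gives
\begin{equation}\label{deriv}
A\xi=0,\qquad A\partial_2\bar\psi=-c\Lambda\one_D .
\end{equation}

By a \emph{sector of order $m$} we mean the space of $H^1$ functions of the form $f(r)\cos m\theta$, or that of the functions $f(r)\sin m\theta$ with $m\ge1$. Different sectors are orthogonal for $\fa$.

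\begin{lemma}\label{spec}
In a sector of order $0$ or $1$, the operator $A$ has exactly one negative eigenvalue and no kernel. In a sector of order $2$, we have $\fa\ge0$, with equality only if $f$ is a multiple of $rU'$. In a sector of order $m\ge3$, $\fa$ is positive definite.
\end{lemma}

\begin{proof}
The essential spectrum of $A$ is $[p^2,\infty)$. By Sturm's oscillation theorem, the number of negative eigenvalues in a sector is the number of zeros in $r>0$ of the solution of $Au=0$ that is regular at the origin.

For $m=2$ this solution is $rU'$, because $\xi=\frac c2rU'\sin2\theta$. It has no zero, which proves the claim for $m=2$. The claim for $m\ge3$ follows because the term $m^2/r^2$ increases with $m$.

For $m=1$ write the radial factor as $rj(r)$, where $j=J_1(kr)/(rJ_1(k))$ for $r\le1$. It has one zero in $(0,1)$. Also $j(1)=1$ and $j'(1)=k^2\gamma/p^2>0$. For $r>1$ we have $(r^3j')'=p^2r^3j$, so $j$ increases there. Hence it has no further zero and does not decay.

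For $m=0$ the solution is $J_0(kr)$ for $r\le1$. It has one zero there, since $j_{0,1}<k<j_{2,1}<j_{0,2}$. The Bessel recurrences and \eqref{match} give
\[
\frac{J_0(k)}{kJ_1(k)}=\frac2{k^2}+\frac2{p^2}+\frac{K_0(p)}{pK_1(p)}>\frac{K_0(p)}{pK_1(p)}>0 .
\]
So at $r=1$ its logarithmic derivative exceeds that of $K_0(pr)$. By constancy of the weighted Wronskian, its quotient by $K_0(pr)$ increases in modulus for $r>1$. Again there is no further zero and no decay.
\end{proof}

The next lemma is the usual argument for forms of index one; compare \cite{We}.

\begin{lemma}\label{indexone}
Let $X$ belong to a sector of order $0$ or $1$. Suppose $AX=g\in L^2$ and $\ip Xg<0$. Then
\[
\fa(u)\ge\frac{\ip ug^2}{\ip Xg}
\]
in that sector, with equality only for multiples of $X$.
\end{lemma}

\begin{proof}
Write $u=tX+u'$ with $t=\ip ug/\ip Xg$. Then $\fa(X,u')=0$ and $\fa(u)=t^2\ip Xg+\fa(u')$. Suppose $u'\ne0$ and $\fa(u')\le0$. Then $\fa\le0$ on the plane spanned by $X$ and $u'$. This plane contains a nonzero vector orthogonal to the negative eigenfunction, contrary to Lemma \ref{spec}.
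\end{proof}

We shall also use a standard consequence of weak compactness. Suppose a quadratic form differs from $\int|\nabla u|^2+p^2u^2\,dx$ by a weakly continuous one. Then it is coercive on every closed subspace of $H^1$ on which it is positive definite.

Let $\bar X_t$ be the flow of $\nabla^\perp\Psi$. It preserves area and the disk $D$, and it commutes with the reflection in the $x_1$-axis. We regard $T$ as the skew-adjoint generator of the group $u\mapsto u\circ\bar X_t$ in $L^2$. Its domain contains $H^1$, and it commutes with multiplication by $\one_D$ and by $w$. For $0<\sigma<\infty$ set
\[
P_\sigma u=\sigma(\sigma+T)^{-1}u=\int_0^\infty\sigma e^{-\sigma s}\,u\circ\bar X_{-s}\,ds .
\]
Let $P_0$ be the orthogonal projection onto $\ker T$, let $P_\infty=I$, and put $Q_\sigma=I-P_\sigma$.

\begin{lemma}\label{avg}
\begin{itemize}
\item[(i)] $P_\sigma$ and its adjoint are strongly continuous in $\sigma\in[0,\infty]$.
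\item[(ii)] $TP_\sigma=\sigma Q_\sigma$ for $\sigma<\infty$, and $\ip{Q_\sigma u}u=\|Q_\sigma u\|_{L^2}^2\le\|u\|_{L^2}^2$ for all $\sigma$.
\item[(iii)] Every function in $\ker T$ vanishes outside $D$ and is even in $x_1$. The functions $\one_D$, $\one_D\Psi$ and $\one_D\Psi^2$ belong to $\ker T$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from the spectral theorem. The first identity in (ii) is the definition of $P_\sigma$. Since $T$ is skew-adjoint, it gives $\ip{Q_\sigma u}{P_\sigma u}=0$ for $0<\sigma<\infty$. This also holds at the endpoints, and (ii) follows.

For $r>1$, the function $\partial_2\Psi=c(U-1+x_2^2U'/r)$ does not vanish, by \eqref{mono}. So $x_1$ is strictly monotone along exterior trajectories. By Poincar\'e recurrence, every invariant subset of the exterior with finite area is null. Hence invariant $L^2$ functions vanish there.

By Sard's theorem, almost every point of $D$ lies on a regular nonzero level of $\Psi$, and hence on a closed streamline. At the highest point of this streamline we have $\partial_1\Psi=cx_1x_2U'/r=0$, so $x_1=0$. The streamline therefore meets its mirror image in the $x_2$-axis, and the two coincide. Thus invariant functions are even in $x_1$. The last assertion is clear.
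\end{proof}

For $\sigma\in[0,\infty]$ we define the bilinear form
\begin{equation}\label{asig}
\fa_\sigma(u,v)=(u,v)_{H^1}-\ip{wQ_\sigma u}v=\fa(u,v)+\ip{wP_\sigma u}v .
\end{equation}
The form $\fa_0$ is symmetric, and Lemma \ref{avg}(iii) gives
\begin{equation}\label{a0}
\fa_0(u,u)=\fa(u)+\mu\|P_0u\|_{L^2}^2\ge\fb(u).
\end{equation}

\section{Proof of Lemma \ref{key}}

\begin{lemma}\label{m1}
Let $\vartheta=\Lambda/(\Lambda+p^2)<1$. For every nonzero $u=f(r)\sin\theta\in H^1$,
\begin{equation}\label{sharp}
\fa(u)+\vartheta k^2\ip u\eta^2>0 .
\end{equation}
\end{lemma}

\begin{proof}
We solve $AX=\one_D\Psi/c$ explicitly. Note that $\Delta(x_2g(r))=x_2\Delta_4g$, where $\Delta_4=\partial_r^2+3r^{-1}\partial_r$. On $[0,1]$ put $v=U-1=p^2k^{-2}(1-j)$, with $j$ as in the proof of Lemma \ref{spec}. Then $v>0$ on $[0,1)$, and
\[
(\Delta_4+k^2)v=p^2,\qquad v(1)=0,\qquad v'(1)=-\gamma,\qquad v''(1)=p^2+3\gamma .
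\]
Let $Y_0=rv'-2v$. Since $\Delta_4(rv')=r(\Delta_4v)'+2\Delta_4v$, we obtain
\[
-(\Delta_4+k^2)Y_0=2k^2v,\qquad Y_0'(1)+\gamma Y_0(1)=R:=p^2+4\gamma-\gamma^2 .
\]
Also $(\Delta_4+k^2)j=0$ and $j'(1)+\gamma j(1)=\gamma\Lambda/p^2$. Define
\[
Y=Y_0-\frac{p^2R}{\gamma\Lambda}\,j\quad(r\le1),\qquad Y=Y(1)U\quad(r\ge1).
\]
Then $Y$ is $C^1$, and $X=x_2Y/(2k^2)$ solves $AX=g:=\one_Dx_2v$.

We claim that
\begin{equation}\label{R}
0<R<2\gamma .
\end{equation}
Since $K_0<K_1$, \eqref{mono} gives $0<\gamma-2<p$. Hence $R=4+p^2-(\gamma-2)^2>0$. For $r>1$, the equation $\Delta_4U=p^2U$ gives
\[
\big(r^4(U'^2-p^2U^2)+2r^3UU'\big)'=-2p^2r^3U^2 .
\]
Integrating over $(1,\infty)$, we find $\gamma^2-p^2-2\gamma>0$. This is the upper bound in \eqref{R}.

Let $V=\int_0^1v^2r^3dr$. Integration by parts gives $\int_0^1vY_0r^3dr=-4V$. Moreover,
\[
-p^2\int_0^1vjr^3dr=k^2V-p^2\int_0^1vr^3dr<k^2V .
\]
Together with \eqref{R}, these relations yield
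\[
\int_0^1vYr^3dr<-4V+\frac{2k^2V}{\Lambda}=-\frac{2V}\vartheta .
\]
As $\|g\|_{L^2}^2=\pi V$, this says that $\ip Xg<-\|g\|_{L^2}^2/(\vartheta k^2)$. Now $g$ is a multiple of $\eta$, so Lemma \ref{indexone} gives \eqref{sharp} when $\ip u\eta\ne0$. If $\ip u\eta=0$, then $u$ is not a multiple of $X$, and the same lemma gives $\fa(u)>0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Expand an odd function in the modes $\sin m\theta$. Only the mode $m=1$ contributes to $\ip u\eta$, and $\mu>\vartheta k^2$. By Lemmas \ref{spec} and \ref{m1}, $\fb$ is nonnegative and vanishes only on multiples of $\xi$. It is therefore positive definite on the orthogonal complement of $\xi$, and hence coercive there.
\end{proof}

Let $u_1=f_1(r)\cos\theta$ be the eigenfunction of $A$ with negative eigenvalue in that sector.

\begin{lemma}\label{even}
For a westward modon, $\fa_0$ is coercive on the space of even $u\in H^1$ with $\ip u{u_1}=0$. Moreover, $\fa_0(u_1,\cdot)$ vanishes on this space and $\fa_0(u_1,u_1)<0$.
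\end{lemma}

\begin{proof}
By Lemma \ref{avg}(iii), $P_0$ annihilates functions that are odd in $x_1$. This gives the assertions about $u_1$. It also shows that the two parities in $x_1$ are orthogonal for $\fa_0$.

If $u$ is odd in $x_1$, it contains only modes $\cos m\theta$ with $m$ odd. Then $\fa_0(u,u)=\fa(u)$, which is positive for $0\ne u\perp u_1$ by Lemma \ref{spec}.

Now let $u$ be even in $x_1$, so that only even $m$ occur. The radial part of $\partial_2\bar\psi/c$ is $h_0=U+\frac r2U'$. By \eqref{deriv} we have $Ah_0=-\Lambda\one_D$, and $\int_Dh_0\,dx=\pi U(1)=\pi$. Lemma \ref{indexone} gives $\fa(v)\ge-\frac\Lambda\pi(\int_Dv\,dx)^2$ for radial $v$, with equality only for multiples of $h_0$. In the westward case $\mu>\Lambda$. Since $\one_D\in\ker T$, we conclude that
\[
\fa_0(u,u)\ge\fa(u)+\frac\mu\pi\Big(\int_Du\,dx\Big)^2\ge0 .
\]
The middle expression vanishes only for multiples of $u_2=rU'\cos2\theta$. But $U'$ has constant sign, so
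\[
\ip{u_2}{\one_D\Psi^2}=-\frac{\pi c^2}2\int_0^1r^4U'(U-1)^2dr>0 .
\]
Hence $P_0u_2\ne0$, and $\fa_0(u_2,u_2)>0$ by \eqref{a0}. Thus $\fa_0$ is positive definite on the stated space, and therefore coercive.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

In this section the modon is westward and all perturbations are odd. All integrals, norms and forms are taken over $\Pi$, and $D^+=D\cap\Pi$. We write $s_\pm=\max(\pm s,0)$. Define
\[
N(\zeta)=\int q_-^2\,dx,\qquad
H(\zeta)=\frac1{2\nu}\|\zeta\|_{L^2}^2-\frac12\|\zeta\|_{H^{-1}}^2-\frac12\Big(\frac1\nu-\frac1\mu\Big)N(\zeta).
\]
These quantities are finite because $q_-\le|\zeta|$ in $\Pi$. They are conserved by odd solutions and invariant under translations in $x_1$.

For $|t|<\mu$ consider the convex functions
\[
F_t(s)=\frac{s_+^2}{2\nu}+\frac{s_-^2}{2(\mu+t)},\qquad G_t(s)=\frac\nu2s_+^2+\frac{\mu+t}2s_-^2 .
\]
Each is the Legendre transform of the other. Since $c<0$, \eqref{mono} shows that $\Psi<0$ in $D^+$ and $\Psi>0$ in $\Pi\setminus\overline D$. Therefore, in $\Pi$,
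\begin{equation}\label{dual}
\bar q=G_0'(\Psi),\qquad \Psi=F_0'(\bar q),\qquad F_0(\bar q)+G_0(\Psi)=\bar q\Psi .
\end{equation}
Write $\phi=\zeta-\bar\zeta=q-\bar q$ and $u=\cG\phi$. Expanding the squares and using $\beta/\nu=-c$, we get
\begin{equation}\label{Hdiff}
H(\zeta)-H(\bar\zeta)=\int\big(F_0(q)-F_0(\bar q)-\Psi\phi\big)dx-\frac12\|u\|_{H^1}^2 .
\end{equation}
By \eqref{dual}, the integrand lies between $\phi^2/(2\mu)$ and $\phi^2/(2\nu)$. Consequently, for $\|\phi\|_{L^2}\le1$,
\begin{gather}
|H(\zeta)-H(\bar\zeta)|+|N(\zeta)-N(\bar\zeta)|^2\le C\|\phi\|_{L^2}^2,\label{upper}\\
\|\phi\|_{L^2}^2\le2\mu\big(H(\zeta)-H(\bar\zeta)\big)+\mu\|u\|_{H^1}^2.\label{lower}
\end{gather}
It remains to control $\|u\|_{H^1}$. We do this with a supporting functional, in which the slope $\mu+t$ serves as the free multiplier. Put
\[
n=\int_{D^+}\Psi^2dx,\qquad \ell=\int_{D^+}\Psi u\,dx,\qquad
\rho(u)=\int\big((\Psi+u)_-^2-\one_D(\Psi+u)^2\big)dx .
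\]

\begin{lemma}\label{support}
Let $|t|<\mu$ and $\tau=(\mu+t)^{-1}-\mu^{-1}$. Then
\[
H(\zeta)-H(\bar\zeta)+\frac\tau2\big(N(\zeta)-N(\bar\zeta)\big)\ge\mathcal D_t(u),
\]
where
\[
\mathcal D_t(u)=\frac12\fa(u)-t\ell-\frac{t^2n}{2(\mu+t)}-\frac t2\int_{D^+}u^2dx-\frac{\Lambda+t}2\rho(u).
\]
\end{lemma}

\begin{proof}
We have $N(\bar\zeta)=\mu^2n$. By \eqref{Hdiff}, the left side equals
\[
\int\big(F_t(q)-F_0(\bar q)-\Psi\phi\big)dx-\frac12\|u\|_{H^1}^2+\frac{t\mu n}{2(\mu+t)} .
\]
Young's inequality gives $F_t(q)\ge q(\Psi+u)-G_t(\Psi+u)$. By \eqref{dual}, the integrand is therefore at least
\begin{align*}
&\phi u+\bar qu+G_0(\Psi)-G_t(\Psi+u)\\
&\qquad=\phi u-\frac w2u^2-\frac t2\one_D(\Psi+u)^2-\frac{\Lambda+t}2\big((\Psi+u)_-^2-\one_D(\Psi+u)^2\big).
\end{align*}
Integrate, and use $\int\phi u\,dx=\|u\|_{H^1}^2$.
\end{proof}

\begin{lemma}\label{rem}
If $\varepsilon=\|\phi\|_{L^2}$ is small, then $|\rho(u)|\le C\varepsilon^{1/4}\|u\|_{H^1}^2$.
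\end{lemma}

\begin{proof}
The integrand of $\rho$ vanishes where $\Psi$ and $\Psi+u$ have the same sign. Elsewhere its modulus is at most $u^2$, and $|\Psi|\le|u|\le C\|u\|_{H^2}\le C\varepsilon$. By \eqref{mono},
\[
|\Psi|\ge C^{-1}x_2\min(|r-1|,1).
\]
So the exceptional set lies in the union of the strip $\{x_2\le\sqrt\varepsilon\}$ and the annulus $\{|r-1|\le C\sqrt\varepsilon\}$. Since $u=0$ on $\partial\Pi$, the integral of $u^2$ over the strip is at most $\varepsilon\|\nabla u\|_{L^2}^2$. Over the annulus it is at most $C\varepsilon^{1/4}\|u\|_{L^4}^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $d(\zeta)=\inf_a\|\zeta-\bar\zeta(\cdot-(a,0))\|_{L^2}$. We claim that there is $\varepsilon_1>0$ such that
\begin{equation}\label{coer}
d(\zeta)\le\varepsilon_1\quad\Longrightarrow\quad d(\zeta)^2\le C\big(|H(\zeta)-H(\bar\zeta)|+|N(\zeta)-N(\bar\zeta)|^2\big).
\end{equation}
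After a translation, $\|\zeta-\bar\zeta\|_{L^2}\le2\varepsilon_1$. The continuous function
\[
a\mapsto\ip{\cG\zeta(\cdot+(a,0))-\bar\psi}{\xi}=a\|\xi\|_{L^2}^2+O(a^2)+O(\varepsilon_1)
\]
vanishes at some $a=O(\varepsilon_1)$. Translating again and using $\bar\zeta\in H^1$, we may assume that $\ip u\xi=0$ and $\|\phi\|_{L^2}\le C\varepsilon_1$.

Choose $t=-\mu\ell/n$. Then $|t|+|\tau|\le C\|u\|_{H^1}\le C\varepsilon_1$, and Lemma \ref{rem} gives
\[
\mathcal D_t(u)\ge\frac12\Big(\fa(u)+\frac{\mu\ell^2}n\Big)-C\varepsilon_1^{1/4}\|u\|_{H^1}^2 .
\]
The expression in parentheses is half the value of $\fb$ at the odd extension of $u$. By Lemma \ref{key}, $\mathcal D_t(u)\ge\frac{c_0}4\|u\|_{H^1}^2$ if $\varepsilon_1$ is small. Lemma \ref{support} now gives
\[
\frac{c_0}4\|u\|_{H^1}^2\le|H(\zeta)-H(\bar\zeta)|+C\|u\|_{H^1}|N(\zeta)-N(\bar\zeta)| .
\]
Together with \eqref{lower}, this proves \eqref{coer}.

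Along a solution, $d$ is continuous in time while $H$ and $N$ are constant. By \eqref{upper} and \eqref{coer}, we have $d\le C\|\zeta_0-\bar\zeta\|_{L^2}$ as long as $d\le\varepsilon_1$. If $\delta_0$ is small, $d$ never reaches $\varepsilon_1$.
\end{proof}

\section{Growing modes}

We return to integrals over $\R^2$. Let $\cH$ be the subspace of even functions or of odd functions in $H^1$.

\subsection{A degree argument}

\begin{lemma}\label{degree}
Let $\sigma_0\ge0$, and let $\cH=\R u_*\oplus\cH_0$ with $\cH_0$ closed. Suppose that $\fa_{\sigma_0}$ is coercive on $\cH_0$, that $\fa_{\sigma_0}(u_*,v)=0$ for all $v\in\cH_0$, and that $\fa_{\sigma_0}(u_*,u_*)<0$. Then $L$ has an eigenvalue $\sigma>\sigma_0$ with a real eigenfunction of the same parity as $\cH$.
\end{lemma}

\begin{proof}
Let $\mathsf A_\sigma$ be the operator on $\cH$ that represents $\fa_\sigma$. Let $\mathsf M_\sigma$ represent the form $(u,v)_{H^1}-\nu\ip{Q_\sigma u}v$. By Lemma \ref{avg}(ii) and $\nu<\kappa^2$, this form is coercive uniformly in $\sigma\in[0,\infty]$. Hence $\mathsf M_\sigma^{-1}$ is uniformly bounded and strongly continuous in $\sigma$. We have
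\[
\mathsf M_\sigma^{-1}\mathsf A_\sigma=I-\Lambda\,\mathsf M_\sigma^{-1}\cG Q_\sigma\one_D ,
\]
and $\one_D:H^1\to L^2$ is compact. So this is a norm-continuous family of compact perturbations of $I$ on $[0,\infty]$. It equals $I$ at $\sigma=\infty$.

We compute its Leray--Schauder degree at $\sigma_0$. Write $u=su_*+u'$ and $v=tu_*+v'$ with $u',v'\in\cH_0$. Let $Su=-su_*+u'$, a reflection of degree $-1$. Then
\[
\fa_{\sigma_0}(Su,v)=-st\,\fa_{\sigma_0}(u_*,u_*)+t\,\fa_{\sigma_0}(u',u_*)+\fa_{\sigma_0}(u',v').
\]
This form is block triangular with coercive diagonal blocks. It stays nondegenerate as the middle term is scaled to zero, and then it is coercive. We can next join it linearly to the form of $\mathsf M_{\sigma_0}$. Every form on this path differs from that of $\mathsf M_{\sigma_0}$ by a compact one. Thus $\mathsf M_{\sigma_0}^{-1}\mathsf A_{\sigma_0}S$ has degree $1$, and $\mathsf M_{\sigma_0}^{-1}\mathsf A_{\sigma_0}$ has degree $-1$.

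By homotopy invariance, $\mathsf A_\sigma u=0$ for some $\sigma\in(\sigma_0,\infty)$ and some $u\ne0$. Then $\phi:=(\kappa^2-\Delta)u=wQ_\sigma u$ belongs to $L^2$, and $(\sigma+T)\phi=wTu=\cB\phi$.
\end{proof}

We shall need two facts about $L$. First,
\[
L\phi=(-T+\beta\partial_1\cG)\phi-\nabla\bar\zeta\cdot\nabla^\perp\cG\phi ,
\]
so $L$ is a compact perturbation of a skew-adjoint operator. A compact perturbation of a generator does not change the essential growth bound of its semigroup \cite[Proposition IV.2.12]{EN}. By \cite[Corollary IV.2.11]{EN}, it follows that for each $s>0$ the spectrum of $L$ in $\{\operatorname{Re}\lambda\ge s\}$ consists of finitely many eigenvalues of finite multiplicity. If there is such an eigenvalue, the growth bound of $e^{tL}$ is the largest real part. The same holds for the restriction of $L$ to odd functions.

Second, \eqref{rel} and \eqref{pert} give
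\begin{equation}\label{sym}
L\partial_1\bar\zeta=L\partial_2\bar\zeta=0,\qquad L\partial_\theta\bar\zeta=c\Lambda\one_D\partial_2\Psi .
\end{equation}

\subsection{Westward modons}

\begin{lemma}\label{west}
For a westward modon, the spectrum of $L$ in the open right half-plane is one real, algebraically simple eigenvalue. Its eigenfunction is even.
\end{lemma}

\begin{proof}
Existence follows from Lemmas \ref{even} and \ref{degree}, with $\sigma_0=0$ and $u_*=u_1$.

Let $\mathcal E$ be a real finite-dimensional invariant space of $L$ on which all eigenvalues have positive real part. It suffices to show that $\dim\mathcal E\le1$. Write $L=-wT\mathcal L$, where $\mathcal L=w^{-1}-\cG$ is symmetric. Then $P_0L=0$, so $P_0$ vanishes on $\mathcal E$. Also $\ip{\mathcal L\phi}\phi$ is conserved by $e^{tL}$. Letting $t\to-\infty$, we see that it vanishes on $\mathcal E$.

Let $\phi\in\mathcal E$ and $u=\cG\phi$. Then $\|u\|_{H^1}^2=\ip\phi{Q_0u}$. Since $w>0$,
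\[
0=\ip{\mathcal L\phi}\phi\ge2\ip\phi{Q_0u}-\int w(Q_0u)^2dx-\|u\|_{H^1}^2=\fa_0(u,u).
\]
Moreover, $\fa_0(\xi,\cdot)=0$, and $\xi\notin\cG\mathcal E$ by \eqref{sym}. So $\fa_0$ is nonpositive on the space $\cG\mathcal E\oplus\R\xi$, of dimension $\dim\mathcal E+1$. By \eqref{a0} and Lemmas \ref{key} and \ref{even}, $\fa_0$ is positive definite on the orthogonal complement of $\{\xi,u_1\}$. This complement has codimension two, so $\dim\mathcal E\le1$.
\end{proof}

\subsection{Slow eastward modons}

\begin{lemma}\label{east}
If $c>0$ and $p\ge p_0(\kappa)$, then $L$ has a positive eigenvalue with an odd eigenfunction.
\end{lemma}

\begin{proof}
Let $\cH$ be the odd subspace and let $\cH_0=\{u\in\cH:\ip u\xi=0\}$. Recall that now $\nu<0$. We verify the hypotheses of Lemma \ref{degree} for a small positive $\sigma_0$.

{\bf Step 1}: \emph{$\fa_\sigma$ is uniformly coercive on $\cH_0$ for small $\sigma$.}
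By Lemma \ref{avg}(ii), applied in $D$ and in its complement,
\[
\fa_\sigma(u,u)=\|u\|_{H^1}^2+|\nu|\,\|Q_\sigma u\|_{L^2(D^c)}^2-\mu\|Q_\sigma u\|_{L^2(D)}^2 .
\]
Suppose $\sigma_n\to0$, $u_n\in\cH_0$, $\|u_n\|_{H^1}=1$ and $\fa_{\sigma_n}(u_n,u_n)\le1/n$. We may assume $u_n\rightharpoonup u$. Then $Q_{\sigma_n}u_n\to Q_0u$ weakly in $L^2$ and strongly in $L^2(D)$. Hence
\[
1+|\nu|\,\|Q_0u\|_{L^2(D^c)}^2-\mu\|Q_0u\|_{L^2(D)}^2\le0 .
\]
So $u\ne0$ and $\fa_0(u,u)\le0$. This contradicts \eqref{a0} and Lemma \ref{key}.

{\bf Step 2}: \emph{Expansion at the translation mode.}
Let $h=\bar\psi/c=\Psi/c+x_2$. Then $Th=-\xi$. Lemma \ref{avg}(ii) gives $P_\sigma\xi=-\sigma Q_\sigma h$. Since $A\xi=0$, it also gives
\[
\fa_\sigma(\xi,v)=-\sigma\ip{wQ_\sigma h}v,\qquad \fa_\sigma(v,\xi)=\sigma\ip{wQ_\sigma v}h .
\]
By Step 1 and the Lax--Milgram theorem, there is a bounded family $z_\sigma\in\cH_0$ with
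\[
\fa_\sigma(z_\sigma,v)=\ip{wQ_\sigma h}v\qquad\text{for all }v\in\cH_0 .
\]
Put $u_*=\xi+\sigma z_\sigma$. Then $\fa_\sigma(u_*,\cdot)$ vanishes on $\cH_0$. We have $Q_\sigma u_*=\xi+\sigma Q_\sigma(h+z_\sigma)$, and $\ip{w\xi}h=0$ by parity in $x_1$. Therefore
\[
\fa_\sigma(u_*,u_*)=\fa_\sigma(u_*,\xi)=\sigma^2\ip{wQ_\sigma(h+z_\sigma)}h .
\]
Along a sequence $\sigma\to0$ we have $z_\sigma\rightharpoonup z$, where $z$ solves the same problem with $\sigma=0$. Testing that problem with $z$ gives $\|z\|_{H^1}^2=\ip{wQ_0(h+z)}z$. Thus $\sigma^{-2}\fa_\sigma(u_*,u_*)$ tends to
\[
m=\mu\|Q_0(h+z)\|_{L^2(D)}^2-|\nu|\,\|h+z\|_{L^2(D^c)}^2-\|z\|_{H^1}^2 .
\]
It remains to show that $m<0$ for large $p$.

Let $Q'u=u-\ip u\eta\eta$ on $L^2(D)$. Since $\eta\in\ker T$, replacing $Q_0$ by $Q'$ does not decrease $m$. Also $Q'h=Q'x_2$. After this replacement, the modes of $z$ of order at least two contribute $-\fa\le0$. We may therefore discard them and assume $z=f(r)\sin\theta$. This gives
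\begin{equation}\label{mbound}
m\le\mu\|Q'x_2\|_{L^2(D)}^2+2\mu\ip{Q'x_2}z_{L^2(D)}-\fb_D(z)-\int_{D^c}\big(|\nu|(h+z)^2+|\nabla z|^2\big)dx ,
\end{equation}
where $\fb_D(z)=\int_D(|\nabla z|^2-k^2z^2)\,dx+\mu\ip z\eta^2$.

{\bf Step 3}: \emph{The interior terms.}
We claim that there is $C_1=C_1(\kappa)$ such that, for $p\ge C_1$ and all $z=f(r)\sin\theta\in H^1(D)$,
\begin{equation}\label{interior}
\fb_D(z)+C_1f(1)^2\ge C_1^{-1}\|z\|_{L^2(D)}^2 .
\end{equation}
As $p\to\infty$, \eqref{match} gives $k\to k_\infty=j_{2,1}$. By \eqref{U}, $\eta$ converges in $L^2$ to some $\eta_\infty$. Also $\vartheta\to1/2$. Passing to the limit in \eqref{sharp}, we find
\begin{equation}\label{limit}
\int_D(|\nabla z|^2-k_\infty^2z^2)\,dx+\frac{k_\infty^2}2\ip z{\eta_\infty}^2\ge0\qquad\text{for }z=f(r)\sin\theta\in H^1_0(D).
\end{equation}
Suppose \eqref{interior} fails with $C_1=n$ for every $n$, and normalize the counterexamples in $L^2(D)$. They are bounded in $H^1(D)$ and their traces tend to zero. A weak limit $z\in H^1_0(D)$ is nonzero and satisfies
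\[
\int_D(|\nabla z|^2-k_\infty^2z^2)\,dx+(\kappa^2+k_\infty^2)\ip z{\eta_\infty}^2\le0 .
\]
Then $\ip z{\eta_\infty}=0$, and $z$ gives equality in \eqref{limit}. Its Euler--Lagrange equation is $-\Delta z=k_\infty^2z$. This is impossible, because $J_1(j_{2,1})\ne0$.

By \eqref{interior}, the first three terms in \eqref{mbound} add up to at most $C(1+f(1)^2)$, with $C$ depending only on $\kappa$.

{\bf Step 4}: \emph{The exterior term.}
Take $p$ so large that $|\nu|\ge p^2/2$. For $0\le s\le1$ put
\[
\tilde f(s)=f(1+s/p),\qquad h_p(s)=\frac{K_1(p+s)}{K_1(p)},\qquad I=\int_0^1\big((h_p+\tilde f)^2+\tilde f'^2\big)ds .
\]
The integral in \eqref{mbound} is at least $\pi pI/2$. By Poincar\'e's inequality, the $L^2(0,1)$ distance from $h_p$ to the constants is at most $2\sqrt I$. Since $h_p\to e^{-s}$ uniformly, we have $I\ge c_2$ for large $p$, where $c_2>0$ is an absolute constant. Also $|f(1)|=|\tilde f(0)|\le1+2\sqrt I$. Hence
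\[
m\le\Big(C-\frac{\pi p}2\Big)I<0
\]
for large $p$. Lemma \ref{degree} completes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm2} and \ref{thm3}}

For Euler flows in bounded domains, Lin \cite{L2} proved that a growing mode implies nonlinear instability. We give a direct argument for \eqref{chm}, based on the bootstrap scheme of Guo and Strauss \cite{GS}. The growth rate may be smaller than the rate at which trajectories separate. To allow for this, we use only a small H\"older exponent in the dependence on the flow.

Work either in $L^2$ or in its odd subspace, and suppose that $L$ has a positive eigenvalue there. Choose an eigenvalue $\lambda$ with the largest real part $\sigma_*>0$, and an eigenfunction $g$. Let $\mathcal E$ be the real span of $\operatorname{Re}g$ and $\operatorname{Im}g$. On $\mathcal E$, the operators $e^{-\sigma_*t}e^{tL}$ and their inverses are uniformly bounded.

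Both $\nabla\cG$ and $\cB$ are bounded as maps
\begin{equation}\label{smooth}
H^{-1}\to L^2,\qquad L^2\to L^4,\qquad L^4\to L^\infty .
\end{equation}
Since $g=(\lambda+T)^{-1}\cB g$, it follows that $\mathcal E\subset L^2\cap L^\infty$. Fix $f\in\mathcal E\setminus\{0\}$.

\begin{lemma}\label{nonlin}
There are $\alpha,\varepsilon_2,C>0$ with the following property. Put $\varepsilon(t)=\delta e^{\sigma_*t}$. The solution of \eqref{pert} with $\phi(0)=\delta f$ satisfies
\[
\|\phi(t)-\delta e^{tL}f\|_{H^{-1}}\le C\varepsilon(t)^{1+\alpha}\qquad\text{as long as }\varepsilon(t)\le\varepsilon_2 .
\]
\end{lemma}

\begin{proof}
Let $C_0=1+\sup_{t\ge0}e^{-\sigma_*t}\|e^{tL}f\|_{H^{-1}}$. We work on a time interval starting at $0$ on which
\begin{equation}\label{boot}
\|\phi(t)\|_{H^{-1}}\le C_0\varepsilon(t).
\end{equation}
Let $X_{t,s}$ be the flow of $\nabla^\perp(\Psi+\cG\phi)$ from time $s$ to time $t$. Define
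\[
S_{t,s}v=v\circ X_{t,s}^{-1},\qquad \bar S_tv=v\circ\bar X_{-t}.
\]
These operators are isometries of every Lebesgue space, and
\begin{equation}\label{duh}
\phi(t)=\delta S_{t,0}f+\int_0^tS_{t,s}\cB\phi(s)\,ds .
\end{equation}
Using \eqref{smooth}, \eqref{boot} and \eqref{duh}, we bound successively $\|\phi\|_{L^2}$, $\|\phi\|_{L^4}$ and $\|\nabla\cG\phi\|_{L^\infty}$ by $C\varepsilon(t)$. Let $M$ be the Lipschitz constant of $\nabla\Psi$. Gronwall's inequality gives
\[
d_{t,s}:=\|X_{t,s}-\bar X_{t-s}\|_{L^\infty}\le C\varepsilon(t)e^{M(t-s)}.
\]

For $\chi\in C_c^\infty$ we use the standard inequality
\[
|\chi(x)-\chi(y)|\le C|x-y|\big(\mathcal M|\nabla\chi|(x)+\mathcal M|\nabla\chi|(y)\big),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator. Both flows preserve area, so
\[
\|\chi\circ X_{t,s}-\chi\circ\bar X_{t-s}\|_{L^2}\le C\min(1,d_{t,s})\|\chi\|_{H^1}.
\]
Choose $\alpha\in(0,1]$ with $\alpha M\le\sigma_*/2$. By duality,
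\begin{equation}\label{holder}
\|(S_{t,s}-\bar S_{t-s})v\|_{H^{-1}}\le C\varepsilon(t)^\alpha e^{\sigma_*(t-s)/2}\|v\|_{L^2}.
\end{equation}

Now define
\[
\tilde\phi(t)=\delta\bar S_tf+\int_0^t\bar S_{t-s}\cB\phi(s)\,ds .
\]
Since $\|\cB\phi(s)\|_{L^2}\le C\varepsilon(s)$, \eqref{duh} and \eqref{holder} give $\|\phi-\tilde\phi\|_{H^{-1}}\le C\varepsilon(t)^{1+\alpha}$. On the other hand, $\tilde\phi$ is the mild solution of
\[
\partial_t\tilde\phi=L\tilde\phi+\cB(\phi-\tilde\phi),\qquad \tilde\phi(0)=\delta f .
\]
If we work in the odd subspace, all functions in this equation are odd. The growth bound of $e^{tL}$ in the chosen space is $\sigma_*$. Therefore
\[
\|\tilde\phi(t)-\delta e^{tL}f\|_{L^2}\le C\int_0^te^{(1+\alpha/2)\sigma_*(t-s)}\varepsilon(s)^{1+\alpha}ds\le C\varepsilon(t)^{1+\alpha}.
\]
This proves the estimate under the assumption \eqref{boot}. If $C\varepsilon_2^\alpha\le1/2$, the estimate strictly improves \eqref{boot}. A continuity argument finishes the proof.
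\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm2} and \ref{thm3}]
The spectral assertions are Lemmas \ref{west} and \ref{east}. In the eastward case, note that $p\ge p_0(\kappa)$ once $\beta/c$ is large.

For Theorem \ref{thm2} we work in $L^2$ and let $\mathcal T$ be the span of $\partial_1\bar\zeta$, $\partial_2\bar\zeta$ and $\partial_\theta\bar\zeta$. For Theorem \ref{thm3} we work in the odd subspace and let $\mathcal T$ be the span of $\partial_1\bar\zeta$ and $\partial_2\bar\zeta$. We claim that $\mathcal E\cap\mathcal T=\{0\}$ in both cases.

In the second case, $L$ vanishes on $\mathcal T$ by \eqref{sym} and is invertible on $\mathcal E$, so the claim holds. In the first case, $\mathcal E=\R f$ and $Lf=\sigma f$. If $f\in\mathcal T$, then \eqref{sym} makes $f$ a multiple of $\one_D\partial_2\Psi$. This function has no $\cos\theta$ mode, so the coefficient of $\partial_\theta\bar\zeta$ in $f$ is zero. Then $Lf=0$, a contradiction.

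Since both spaces are finite-dimensional, there is $c_3>0$ such that
\begin{equation}\label{trans}
\operatorname{dist}_{H^{-1}}(\delta e^{tL}f,\mathcal T)\ge c_3\varepsilon(t)\qquad\text{for all }t\ge0 .
\end{equation}

An orientation-preserving rigid motion that fixes $\bar\zeta$ must preserve $\partial D$, the singular support of $\bar\zeta$. It is then a rotation about the origin, and hence the identity. Since $\bar\zeta$ decays, it follows that $\bar\zeta\circ R_n\to\bar\zeta$ in $H^{-1}$ forces the rigid motions $R_n$ to tend to the identity. The map $R\mapsto\bar\zeta\circ R$ is differentiable there, with injective derivative. So every point of the relevant orbit, $\mathcal O'$ or $\mathcal O$, at distance $O(\varepsilon)$ from $\bar\zeta$ lies within $o(\varepsilon)$ of $\bar\zeta+\mathcal T$.

Both orbits are invariant under the change to the moving frame. By Lemma \ref{nonlin} and \eqref{trans}, the distance from $\zeta(t)$ to the relevant orbit is therefore at least
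\[
c_3\varepsilon(t)-C\varepsilon(t)^{1+\alpha}-o(\varepsilon(t)).
\]
Fix $\varepsilon_3\le\min(1,\varepsilon_2)$ so small that this is at least $c_3\varepsilon_3/2$ when $\varepsilon(t)=\varepsilon_3$. For $\delta<\varepsilon_3$, this happens at the time $t=\sigma_*^{-1}\log(\varepsilon_3/\delta)$. Both theorems follow with $\varepsilon_0=c_3\varepsilon_3/2$.
\end{proof}

\end{document}
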